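\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\newtheorem{problem}[definition]{Open Problem}
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\gpres}[2]{\mathrm{Gp}\langle #1 \mid #2\rangle}
\newcommand{\sgpres}[2]{\mathrm{Sg}\langle #1 \mid #2\rangle}
\newcommand{\sh}[1]{\langle #1\rangle}
\newcommand{\res}{\operatorname{res}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\cl}{\operatorname{ceil}}
\newcommand{\BS}{\mathrm{BS}}

\begin{document}

\title{Subsemigroups of random one-relator groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper studies finitely generated subsemigroups of random groups (that is, groups presented by $k\geq2$ generators and $s\geq1$ long random relators, with $k$ and $s$ fixed). A self-simulating finite automaton is used to show that, with probability tending to $1$, such a group contains a finitely generated subsemigroup with no finite Malcev presentation, and a finitely generated submonoid with undecidable membership problem. Thus, although every one-relator group is coherent, almost none is Malcev coherent. An appendix determines the Malcev coherent Baumslag--Solitar groups and exhibits a one-relation cancellative semigroup that is not Malcev coherent. These results answer four questions of Cain.
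\end{abstract}

\section{Introduction}

The standard model of a typical finitely presented group is a presentation
\begin{equation}\label{eq:random}
\gpres{a_1,\ldots,a_k}{r_1,\ldots,r_s},
\end{equation}
where $k\geq2$ and $s\geq1$ are fixed and the $r_i$ are long random words. Such groups satisfy strong small cancellation conditions, and so are hyperbolic and automatic. When $s=1$ they are also coherent, since Jaikin-Zapirain \& Linton \cite{JL} have proved that every finitely generated subgroup of a one-relator group is finitely presented.

The corresponding property for subsemigroups is \emph{Malcev coherence}: every finitely generated subsemigroup should be determined, among group-embeddable semigroups, by finitely many relations. Virtually free groups are Malcev coherent \cite{CRRb}, as are their direct products with abelian groups \cite{Cai09}. Cain \cite{Cai13} used automatic structures to add to this list the Baumslag--Solitar semigroups with unequal parameters. He asked whether one can also add the remaining Baumslag--Solitar semigroups, the Baumslag--Solitar groups, all one-relator groups, and all one-relation cancellative semigroups.

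The present paper shows that Malcev coherence fails for almost all one-relator groups, and indeed for almost all groups \eqref{eq:random}. It also shows that almost every such group contains a finitely generated submonoid with undecidable membership problem, and that finite automata over the group accept all recursively enumerable languages (Theorem~\ref{thm:main}).

Membership in finitely generated submonoids is decidable in free groups \cite{Ben}. Rips \cite{Rip} built special small cancellation groups in which it is not. The first one-relator examples are due to Gray \cite{Gra}; these, and the later ones of Foniqi, Gray \& Nyberg-Brodda \cite{FGN}, are not hyperbolic. Whether a hyperbolic one-relator example exists is Problem~20.68 of the Kourovka Notebook (see \cite{LN}, and \cite{FG} for related decidability results). By Theorem~\ref{thm:main}, almost every one-relator group is such an example.

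The proof has two parts. Sections~\ref{sec:automaton} and~\ref{sec:errors} construct a finite automaton over a Coxeter group that can simulate its own runs, and show that every faulty simulation leaves a trace in the group. The idea of self-simulation comes from work of G\'acs on cellular automata \cite{Gac} and of Durand, Romashchenko \& Shen on tilings \cite{DRS}. Section~\ref{sec:complex} finds a subgroup of a random group that resembles the Coxeter group closely enough to carry the automaton. It follows Calegari \& Walker \cite{CWa} and Calegari \& Wilton \cite{CWi} in gluing together copies of one relator so sparsely that no further relations arise. Calegari \cite{Cal} has obtained in this way subgroups commensurable with Coxeter groups of any fixed rank. Here, however, the number of cells at each edge must grow like a power of the relator length, and a different gluing is needed.

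An appendix in Section~\ref{sec:appendix} answers Cain's other three questions.

\section{Preliminaries}

\subsection{Malcev presentations and automata}

Let $S$ be a group-embeddable semigroup and $A$ a finite alphabet representing generators of $S$. The \emph{universal group} of $S$ is the group presented by $A$ and all relations that hold in $S$. The semigroup $S$ has a finite Malcev presentation if and only if this group is finitely presented (see \cite{Cai05}). In that case, any set of defining relations on $A$ has a finite subset that already defines the universal group.

All the failures of Malcev coherence below come from the following fact.

\begin{theorem}[\cite{Bau}]\label{thm:wreath}
The group $\Z\wr\Z=\gpres{a,t}{[a,t^{-j}at^j]\ (j\geq1)}$ is not finitely presented.
\end{theorem}

A \emph{$G$-automaton} is a non-deterministic finite automaton, with empty transitions allowed, each of whose transitions carries an element of the group $G$. It accepts a word if some successful path for that word has product $1$. An automaton is \emph{trim} if each state lies on a successful path.

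\subsection{Random groups and small cancellation}

In \eqref{eq:random}, the $r_i$ are chosen independently and uniformly from the cyclically reduced words of length $\ell$. A statement holds \emph{almost surely} if its probability tends to $1$ as $\ell\to\infty$. [No attempt is made to keep constants small.]

\begin{theorem}[Greendlinger's Lemma; {\cite[Sections V.4 and V.9]{LS}}]\label{thm:green}
If a presentation over a free group or a free product satisfies $C'(1/30)$, then every non-empty reduced word representing $1$ contains more than $9/10$ of a cyclic conjugate of a relator or its inverse.
\end{theorem}

\section{A self-simulating automaton}\label{sec:automaton}

Let $m$ be a large even number. Let $Q$ be a finite set of \emph{colours}, divided into two \emph{sides} $Q_0$ and $Q_1$, and let
\[
W=\gpres{Q}{c^2\ (c\in Q),\ (cc')^{m/2}\ (c\in Q_0,\ c'\in Q_1)}.
\]
A word over $Q$ is \emph{reduced} if no two adjacent letters are equal. An \emph{alternation} is a word $cc'cc'\cdots$ with $c$ and $c'$ on opposite sides. By Theorem~\ref{thm:green}, a non-empty reduced word representing $1$ contains an alternation longer than $9m/10$. If $y$ and $c$ lie on the side opposite to $x$, then in $W$
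\begin{equation}\label{eq:tiles}
(yx)^{(m-2)/2}=xy,\qquad (cx)^{(m-4)/2}c=xcx.
\end{equation}

Here is the plan. Suppose that the states of an automaton, as well as the letters it emits, are colours. Given a run from $x_0$ to $x_t$ emitting $v$, write down the first word in \eqref{eq:tiles} for each step from $x$ to $y$, and the second for each emission of $c$ by $x$. The result is a much longer word equal in $W$ to $x_0vx_t$. The aim is an automaton that can itself emit these longer words, so that the process can be repeated. It has too few states to remember a colour or to count out each alternation exactly. It will therefore inspect only four letters of each alternation and leave the group to check the rest.

\subsection{Parameters}

`Bounded' will mean bounded independently of $m$. Put
\[
D=\lceil m^{10^{-11}}\rceil,\qquad B=12D,\qquad \sh{n}=12\lfloor n/B\rfloor,\qquad \phi(n)=\sh{n+m-3}.
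\]
The sequence $0,\phi(0),\phi^2(0),\ldots$ increases until it reaches a fixed point $O\leq m/(D-1)$. It does so in boundedly many steps, since $O-\phi(n)\leq(O-n)/D+12$. Fix an absolute constant $R$ such that $\phi^R(0)=O$ and $D^{R-1}>2m$ for all large $m$. Put $L=4R+5$ and $\kappa=2\cdot40^{R+1}$, and assume that $m\equiv10\pmod\kappa$.

Let $\mathcal N$ be the smallest set that contains $0$, $1$, $4-m$, $O+m-4$, $O+m-3$ and that contains $\sh{n+i}$ and $\sh{n+i}+3-m$ whenever $n\in\mathcal N$ and $|i|<B$. Its elements have modulus at most $2m$. The two operations are within $24$ of affine maps of ratio $1/D$. So an element is determined, up to a bounded error, by the starting value and the last $R$ choices between the two operations. Hence $|\mathcal N|$ is bounded.

Fix a recursively enumerable language $\Lambda\subseteq\Sigma^+$. Reversing a grammar for $\Lambda$ gives a finite rewriting system over some $\Sigma'\supseteq\Sigma$ and a symbol $\triangleright$ such that a word in $\Sigma^+$ lies in $\Lambda$ if and only if it can be rewritten to $\triangleright$.

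\subsection{Layers}

A \emph{hue} consists of a \emph{level} modulo $L+1$, one of $4^{L+1}$ \emph{tags}, and a \emph{clock} modulo $\kappa$. Its side is the parity of its clock. A \emph{badge} $X$ consists of:
\begin{itemize}
\item a kind, which is \emph{loud} or one of the three \emph{silent} kinds \emph{initial}, \emph{joint} and \emph{final};
\item a hue and, if $X$ is loud, an \emph{emitted hue} on the opposite side;
\item sets of hues $A_1(X)\subseteq\cdots\subseteq A_L(X)$, all of which contain the emitted hue (if any) and none of which contains the hue of $X$;
\item a \emph{residue} $\res X\in\{0,\ldots,B-1\}$, a \emph{weight} $\wt X\in\mathcal N$ and a \emph{ceiling} $\cl X\in\mathcal N$;
\item a \emph{test number} in $\{0,\ldots,5\}$, a flag saying whether $X$ is \emph{linked}, and a \emph{symbol}, which is blank or in $\Sigma'$.
\end{itemize}
[Hues prevent accidental cancellation. The three numbers limit the lengths of alternations. The symbols carry the computation.]

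A \emph{place} is either a silent badge, or a loud badge $X$ together with an \emph{emitted badge} whose hue is the emitted hue of $X$. The \emph{tape} of a sequence of badges is the word formed by the non-blank symbols of its loud members.

\begin{definition}
A \emph{layer} is a sequence of places along which the level is constant, the clock increases by $1$, and the residue increases modulo $B$ by the weight of the place just left. It begins with an initial place and ends with a final one. If it has no other places, it is a \emph{top layer}. Otherwise it must have the form $s_0S_1s_1\cdots S_ns_n$, where $s_1,\ldots,s_{n-1}$ are joints and each \emph{strand} $S_i$ consists of at least $12$ loud places. There must also be badges $X_0,\ldots,X_n$, of which precisely $X_0$ is initial and precisely $X_n$ is final, satisfying the following rules.
\begin{enumerate}
\item[(L1)] Each $S_i$ is a T-strand or an E-strand.

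A \emph{T-strand} emits the badges $X_i,X_{i-1},\ldots,X_i,X_{i-1}$. Here $X_i$ has the same level as $X_{i-1}$ and clock one greater, neither has its hue in the set $A_L$ of the other, and $\wt X_{i-1}\geq0$ if $X_i$ is loud. Its \emph{nominal length} is $\nu=m-2$.

For an \emph{E-strand}, $X_{i-1}=X_i$ is loud. It emits $Z,X_i,Z,\ldots,X_i,Z$, where the hue of $Z$ is the emitted hue of $X_i$. Its nominal length is $\nu=m-3$.

If $X_i$ is loud, exactly one of $S_i$ and $S_{i+1}$ is an E-strand.
\item[(L2)] For a place in or next to $S_i$, the set $A_1$ contains all hues with the level of $X_i$ and all hues emitted in $S_{i-1}$, $S_i$ or $S_{i+1}$. Each $A_{j+1}$ contains $A_j(X_{i-1})\cup A_j(X_i)$.
\item[(L3)] The place $s_i$ has weight $0$, residue divisible by $12$, and ceiling $\sh{\cl X_i-\res X_i}$. The places of $S_i$ have ceiling $O+\nu-1$. They have weight $1$, except for the last, whose weight is $4-m$ in an E-strand and $3-m+\sh{\res X_{i-1}+\wt X_{i-1}}$ in a T-strand.
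\item[(L4)] The first four test numbers are $3,1,4,2$ in a T-strand, and $5,1,j,2$ in an E-strand, where $j$ is the test number of $X_i$. All other test numbers are $0$. The linked places are the second and fourth of each strand.
\item[(L5)] The E-strands have empty tapes. The tapes of the T-strands $S_i$ are the successive outputs of a fixed finite transducer that reads their badges $X_{i-1}$ and writes boundedly many symbols at each step. If $X_0$ has a symbol in $\Sigma$, the transducer copies the tape it reads and prefixes this symbol. If $X_0$ is blank, it copies the tape while applying one rewriting rule, chosen non-deterministically.
\end{enumerate}
\end{definition}

By (L3), the length of a strand is congruent to $\nu$ modulo $12$. The rules can be checked by an automaton that stores five badges and a bounded amount of further information. There are only boundedly many badges with each residue. So for large $m$ the layers are recognized by a trim non-deterministic automaton, without empty transitions, with at most $B^{20}$ transitions. Let $\mathcal T$ be the set of these transitions.

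\subsection{Runs}

Fix a positive integer $u$. Assume that $Q$ contains $\mathcal T\times\mathcal T\times\{0,\ldots,2u\}$; any other colours play no role. The three components of a colour are its \emph{type}, \emph{digit} and \emph{spare}. A colour inherits a place, a badge, a hue and its side from its type.

A colour \emph{passes test $j$ against} $\theta\in\mathcal T$ under the following conditions:
\begin{center}
\begin{tabular}{ll}
$j=0$: always; & $j=3$: its type can follow $\theta$;\\
$j=1$: its type is $\theta$; & $j=4$: it is not linked, or its digit is $\theta$;\\
$j=2$: its digit is $\theta$; & $j=5$: its badge is the badge emitted by $\theta$.
\end{tabular}
\end{center}
A colour $y$ \emph{may follow} $x$ if its type can follow that of $x$ and, when $y$ is linked, their digits agree. A loud colour $x$ \emph{may emit} $c$ if $c$ has the badge emitted by $x$ and passes the test of $x$ against the digit of $x$. [There is no circularity: layers mention only the numbers of the tests.]

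\begin{definition}
A \emph{run} is a sequence of colours $x_0,\ldots,x_t$, each of which may follow the one before, in which each loud member emits a permitted colour. As an exception, a loud first or last member may be \emph{mute} and emit nothing. If $t=0$, the sole member must emit a colour. The \emph{label} of a run is the word emitted.

A run is \emph{honest} if its members can be given integer \emph{positions} with
\[
p(x_{i+1})=p(x_i)+\wt x_i,\qquad p(x_i)\equiv\res x_i\pmod B,\qquad 0\leq p(x_i)\leq\cl x_i.
\]
It is \emph{full} if $x_0$ is initial and $x_t$ is final. It is \emph{accepting} if it is honest and full and has tape $\triangleright$.
\end{definition}

The labels of accepting runs form a regular language.

The places of a run $w$ form a subword of a layer. Choose one such layer, together with its badges $X_i$, once and for all. The strands of $w$ are its intersections with the $S_i$. A strand is \emph{complete} if $w$ contains both adjacent silent places. It is \emph{good} if it is complete and its label is an alternation of nominal length. The label of a good strand is then one of the two words on the left of \eqref{eq:tiles}. Call $x$ its \emph{entry}; its \emph{exit} is $y$ for a T-strand and $x$ for an E-strand. A \emph{stretch} is a maximal sequence of consecutive good strands in which each exit equals the next entry.

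\begin{lemma}\label{lem:parent}
Each stretch of an honest run determines a shorter honest run $w'$, its \emph{parent}. If $w'$ has first and last members $x'$ and $y'$ and label $v$, then the label of the stretch equals $x'vy'$ in $W$.
\end{lemma}

\begin{proof}
The members of $w'$ are the first entry and the exits of the T-strands. In a good strand the first two members share a digit, which by test~1 is the type of the entry $x$. The next two share a digit, which by test~2 is the digit of $x$. The remaining two tests in (L4) therefore say precisely that $y$ may follow $x$, or that $x$ may emit $c$. By (L1), every loud member of $w'$ has exactly one E-strand in the stretch, except perhaps the first and last, which are otherwise declared mute. So $w'$ is a run, and \eqref{eq:tiles} gives the assertion about labels.

Let a member $x$ of $w'$ be the entry or exit at a silent place of position $o$. Put $p(x)=Do+\res x$, so that $\sh{p(x)}=o$. By (L3), $o$ is unchanged across a good E-strand and increases by $\sh{\res x+\wt x}$ across a good T-strand with entry $x$. Thus $p$ is well defined and increases by $\wt x$. Finally, $0\leq o\leq\sh{\cl x-\res x}$ gives $0\leq p(x)\leq\cl x$.
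\end{proof}

Notice that $x'$ is mute if and only if the strand of the layer just before the stretch is an E-strand, and dually for $y'$.

\begin{definition}
A word is \emph{clean} if it has the form $z_1z_2z_3$, where $z_1$ consists of blank initial colours, $z_2$ is non-empty and consists of initial colours with symbols in $\Sigma$, $z_3$ consists of final colours, and no letter equals either of the two before it. Its \emph{content} is the word formed by the symbols of $z_2$.
\end{definition}

\begin{definition}
A \emph{thick complex} is a finite connected $2$-complex with edges coloured by $Q$ such that:
\begin{itemize}
\item each vertex meets exactly one edge of each colour;
\item each $2$-cell is bounded by an alternation of length $m$;
\item all but at most $u$ of the alternations of length $m$ that begin with any given oriented edge bound $2$-cells.
\end{itemize}
\end{definition}

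In a thick complex, a vertex and a word determine a walk. Walks that are homotopic relative to their ends have words that are equal in $W$.

\begin{proposition}\label{prop:complete}
Let $\lambda\in\Lambda$. In any thick complex there is a vertex from which some clean word with content $\lambda$ and the label of some accepting run determine homotopic walks.
\end{proposition}

\begin{proof}
Start, at any vertex, with a run on a top layer whose residues, weights and ceilings are $0$ and whose sets $A_j$ are empty. Given an honest full run $x_0,\ldots,x_t$ whose label $v$ is read from a given vertex, construct another as follows.

First choose the spares of $x_0,x_1,\ldots$ in turn; this does not affect the label. At the vertex reached just before $x_j$ emits, require $2$-cells with colours $x_{j-1},x_j$ and with colours $c,x_j$, where $c$ is the colour that $x_j$ emits, if any. Each requirement excludes at most $u$ of the $2u+1$ spares.

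Now form a layer with a strand of nominal length for each step and each emission, taking as the $X_i$ the badges of the given run. Make its level one lower, and start its clock on the side opposite to $x_0$. Then every loud place is on the side opposite to the hue it emits. Take the smallest sets $A_j$ allowed by (L2). By induction, $A_j$ consists of hues from the $j$ levels above and at most $4^j$ others. So the tags can be chosen to keep each hue out of the set $A_L$ of its own place and those of its neighbours, as (L1) will require at the next stage.

Give the silent places corresponding to $x_j$ the position $\sh{p(x_j)}$, which is at most $\phi(O)=O$. Rule (L3) then determines positions that respect the ceilings, and these determine the residues. In a strand with entry $x$, let the first two digits be the type of $x$ and the next two the digit of $x$. The result is an honest full run emitting the words \eqref{eq:tiles}. By the choice of spares, its label is homotopic to $x_0vx_t$, both being read from the far end of the edge coloured $x_0$.

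Let the successive initial colours carry the letters of $\lambda$ from right to left, followed by one blank for each step of a rewriting of $\lambda$ to $\triangleright$. By (L5), the last run can be made accepting. Its label is homotopic to a word with content $\lambda$, which is clean because successive levels differ by $1$.
\end{proof}

\section{Every error leaves a trace}\label{sec:errors}

This section proves a converse to Proposition~\ref{prop:complete}. Throughout, $w$ is an honest run with first member $x$ and last member $y$. The ends of a parent $w'$ are $x'$ and $y'$. For an end $x$ of a run, let $E(x)$ consist of the emitted hue of $x$ if $x$ is mute, and be empty otherwise. A \emph{syllable} of a word is a maximal subword of constant hue. Each strand emits two hues. Call the hue of $Z$ in (L1) \emph{horizontal}, and those of $X_{i-1}$ and $X_i$ \emph{vertical}.

By honesty, the label $v$ of a strand is shorter than $1.1m$. If $v$ contains a maximal alternation $f$ longer than $3m/4$, shorten it: delete $m$ letters if $|f|\geq m$, and otherwise replace $f$ by the equal alternation of length $m-|f|$. The result (or $v$ itself, if there is no such $f$) is the \emph{remnant} of the strand.

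\begin{lemma}\label{lem:remnant}
A remnant is reduced and has no alternation longer than $3m/4$. If the strand is complete but not good, then either the remnant has at least $7$ syllables, or it has more than $m-\nu$ syllables and retains the first or last letter of $v$.
\end{lemma}

\begin{proof}
This is clear if $v$ is unchanged. Otherwise the remnant is reduced by the maximality of $f$, and has length at most $0.6m$. Suppose the strand is complete but not good. If $|v|\neq\nu$, the remnant has at least $\bigl||v|-m\bigr|\geq9$ letters, and at most two adjacent pairs of equal hue. If $|v|=\nu$, then $f\neq v$, and the replacement for $f$ is longer than $m-\nu$.
\end{proof}

Say that $w$ \emph{overshoots on the left} if $x$ lies in a strand that has more than $\nu$ members in $w$ and is followed by a stretch. Define overshooting on the right dually.

\begin{lemma}\label{lem:overshoot}
There are no honest runs $w_0,\ldots,w_R$ that all overshoot on the same side, with each $w_{i+1}$ the parent of the stretch concerned in $w_i$.
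\end{lemma}

\begin{proof}
Choose positions for $w_0$ and pass them to parents as in Lemma~\ref{lem:parent}. Suppose $w$ overshoots on the left and $x'$ is loud. By (L3) and the condition on weights in (L1), the last member of the first strand has position at most $\sh{p(x')}+\nu-1$. So $p(x)<\sh{p(x')}$, whence $p(x')\geq D(p(x)+1)$. As positions are at most $2m<D^{R-1}$, this settles the left.

If $w$ overshoots on the right, then $\sh{p(y')}+\nu\leq p(y)\leq O+\nu-1$. Thus $\sh{p(y')}<O$ and $\sh{p(y)}\geq\phi(\sh{p(y')})$. As $\phi^R(0)=O$, this settles the right.
\end{proof}

Overshooting will be detected by mapping $W$ onto the dihedral group of order $m$, identifying all colours on the same side. A word whose letters alternate between the sides maps to $1$ only if $m$ divides its length. A word of one hue maps to $1$ or to the image of a single letter. This gives the following observation.
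\begin{itemize}
\item[($*$)] Let $x$ lie in a strand with label $v$ that is followed by a stretch. Suppose that $vx'=gg'$ in $W$, where the hues of $g$ lie in $E(x)$ and those of $g'$ in $E(x')$. Then $m-3\leq|v|\leq m-1$, and $w$ overshoots on the left.
\end{itemize}
Indeed, $|v|+1+i+i'=m$ for some $i,i'\in\{0,1\}$, where $i=1$ only if $x$ is mute and $i'=1$ only if the strand is an E-strand.

Now define reduced words $\beta(w)$, $K(w)$, $\beta'(w)$, whose product equals the label of $w$ in $W$, by induction on the length of $w$. Replace the label of each strand that is not good by its remnant, and the label of each stretch by
\[
x'\,\beta(w')\,K(w')\,\beta'(w')\,y'.
\]
Cancel adjacent equal letters until the word is reduced. Let $\beta(w)$ be the first syllable if its hue is in $E(x)$, and empty otherwise. Let $\beta'(w)$ be the last syllable of the rest if its hue is in $E(y)$, and empty otherwise. What remains is the \emph{core} $K(w)$.

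To follow the cancellation, go back to the word just before it. Remove the cores $K(w')$, cut between adjacent remnants, and reduce each part separately. Call these parts \emph{plugs}. There are three sorts:
\begin{itemize}
\item a remnant, possibly with $\beta'(w')y'$ attached from a stretch on its left and $x'\beta(w')$ from a stretch on its right;
\item a word $\beta'y'x'\beta$ between two stretches, where $y'\neq x'$ have the same badge;
\item a word $x'\beta(w')$ or $\beta'(w')y'$ at a silent end of $w$.
\end{itemize}
The hues of a plug of the first sort are those of its strand. The hues of any other are that of $x'$ or $y'$ (vertical) and any in $E(x')$ or $E(y')$ (horizontal). A plug is \emph{inner} if it comes from a complete strand or lies between two stretches, and \emph{outer} otherwise. Only the first and last plugs can be outer.

Consecutive plugs \emph{touch} if no non-empty core separates them. The \emph{body} of a plug is obtained by deleting, at each end, the outermost syllable if its hue is a hue of a plug touching that end. Finally, a hue is \emph{$j$-remote} from an end $x$ if it lies in $A_j(x)\setminus E(x)$.

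\begin{lemma}\label{lem:core}
For every honest run $w$:
\begin{enumerate}
\item The cores of the parents and the bodies of the inner plugs survive intact in $K(w)$. Each such body has at least two letters; if it comes from a strand, it contains two consecutive syllables of the remnant.
\item If $K(w)$ is empty, then the clock of $y$ exceeds that of $x$, modulo $\kappa$, by a number between $1$ and $\kappa/2$. Moreover, the emitted hue of either end, if it is loud, lies in the set $A_{R+1}$ of the other.
\item If $K(w)$ is non-empty, then the hue of its first letter is $(2R+2)$-remote from $x$, and that of its last letter is $(2R+2)$-remote from $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Proceed by induction on the length of $w$. Every argument has a left--right dual.

Consider a stretch beginning at $s_i$. Call the hues of $S_i$ (or the hue of $X_0$, if $i=0$) its \emph{preceding hues}. The vertical ones lie outside $A_L(x')$, and a horizontal one lies in $E(x')$. With (L2), this gives:
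\begin{itemize}
\item[($**$)] A hue that is $j$-remote from $x'$, where $j<L$, is not a preceding hue. If the plug before the stretch is outer, this hue is $(j+1)$-remote from $x$.
\end{itemize}
The plug before the stretch uses only preceding hues, except perhaps in the prefix $\beta'$ of a plug $\beta'y'x'\beta$. So by (3) for $w'$, it does not cancel with $K(w')$.

Next, touching plugs share at most one hue. If they come from adjacent strands $S_i$ and $S_{i+1}$, they share only the hue of $X_i$. For their other hues have different clocks if both are T-strands, and otherwise one lies in $A_1(X_i)$ and one outside $A_L(X_i)$. If they are separated by an empty core, a shared hue must be horizontal in both. For the vertical hues on the left have the clock of $x'$ or one less, and those on the right have the clock of $y'$ or one more, so these differ by (2). A horizontal hue on the left is the emitted hue of $x'$, so by (2) it lies in $A_L(y')$, which the vertical hues on the right do not; and dually.

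Consider the plug of a complete strand. At each end, the attachments and the passage to the body affect at most one syllable of the remnant for a T-strand, and at most two for an E-strand; that is, at most $m-\nu-1$. They affect none at an end where the original letter is retained, since its hue is not the vertical hue belonging to that end. By Lemma~\ref{lem:remnant}, two syllables are left. The body of a plug $\beta'y'x'\beta$ contains $y'x'$.

Cancellation between plugs is therefore confined to the shared syllables where they touch. Moreover, if the first plug is outer, its hues include $E(x)$, and the body or core that follows begins with none of its hues. So $\beta(w)$ takes nothing from that body or core. This proves (1).

For (2), suppose $K(w)$ is empty. By (1), there is no inner plug. So there is at most one stretch, and its parent has empty core. Let $e$ be the length of the label of $w$, and $t$ its number of steps, which is the difference of the clocks.

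Suppose there is no stretch. Then either $w$ is a top layer, or it has at most one silent member. Each strand label is equal in $W$ to a product of two words of constant hue, these being hues that would continue the label on its left and right. By the dihedral quotient, its length is $0$, $m-2$, $m-1$ or $m$. In particular $t\geq1$. As $m\equiv10$, the numbers $e$ and $t$ are congruent modulo $\kappa$ to numbers in $[0,40]$ and $[1,40]$. By (L2), the emitted hue of either end lies in the set $A_1$ of the other.

Suppose there is a stretch, and let $e'$, $t'$ be the numbers for its parent. The product of the two plugs reduces to $\beta(w)\beta'(w)$, and they share at most a horizontal hue. So the first plug is a word with hues in $E(x)$ times a word with hues in $E(x')$. It is therefore not $x'\beta(w')$, and ($*$) applies. The same holds on the right. If the two outer strands have labels of lengths $n_1$ and $n_2$, then
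\[
e=n_1+n_2+(m-2)t'+(m-3)e',\qquad t=e+t'+e'+(\text{number of mute ends}).
\]
Modulo $\kappa$, this multiplies the bound on $e'$ and $t'$ by at most $40$ and keeps $t$ positive. The emitted hue of $x$ is either vertical, and so in $A_1(y)$, or is the emitted hue of $x'$; and $A_j(y')\subseteq A_{j+1}(y)$. By Lemma~\ref{lem:overshoot}, one passes to a parent at most $R$ times before reaching a run with no stretch. This proves (2).

For (3), the hue of the first letter of $K(w)$ is not in $E(x)$, by construction. If this letter comes from the first plug, its hue is in $A_1(x)$. If it comes from a plug touching the first, its hue is vertical, or belongs to the next strand, or is the emitted hue of $y'$ for a parent with empty core. By (L2) and (2), it then lies in $A_{R+2}(x)$. In the only remaining case, the first plug is $\beta(w)$ and the letter is the first of a parent's core. Then $w$ overshoots by ($*$), and the index of remoteness rises by one by ($**$). By Lemma~\ref{lem:overshoot}, this case occurs at most $R$ times in succession.
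\end{proof}

\begin{lemma}\label{lem:short}
No alternation in $K(w)$ is longer than $3m/4+8$.
\end{lemma}

\begin{proof}
The word $K(w)$ contains the cores of the parents of $w$, of their parents, and so on. Let $a$ be the first letter of one of these cores. The first claim is that the two letters before $a$, where they exist, have hues different from that of $a$.

To see this, descend from the run with this core towards $w$. At each step, ($**$) shows that the letters gained immediately on the left have hues different from that of $a$. An inner plug supplies two such letters. After an outer plug, the hue of $a$ is still remote, with index one greater. A step that gains no letter is an overshoot, by ($*$). So two letters are gained within $2R+2$ steps, while the index stays below $L$. This proves the claim.

Therefore an alternation, with one letter removed from each end, crosses no boundary of such a core. It lies in the reduced product of a sequence of touching plugs of one run. In this product, the hue of the first letter of a body is not a hue of the previous plug, whereas the hues of the two letters before it are. The dual also holds. After one more letter is removed from each end, the alternation thus lies in a single body or a single syllable. A body consists of part of a remnant and at most two further syllables at each end, so Lemma~\ref{lem:remnant} completes the proof.
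\end{proof}

Suppose now that the label of an accepting run $w$ equals a clean word $z$ in $W$. Then $K(w)z^{-1}=1$. By Lemma~\ref{lem:short}, the reduced form of $K(w)z^{-1}$ has no alternation longer than $3m/4+10$. By Theorem~\ref{thm:green}, $K(w)$ and $z$ are the same word. So $K(w)$ consists of initial colours followed by final ones.

By Lemma~\ref{lem:core}, an inner plug would contribute a colour that is neither initial nor final, unless $w$ has just one strand. In that case its remnant has at least three syllables, and so has a final colour before an initial one. Hence $w$ has no inner plug, and consists of a single stretch. Its parent $w'$ is honest and full, and $K(w)=x'K(w')y'$. Repeat the argument until a top layer is reached. The initial colours in $z$ are those of the successive parents, so by (L5) the content of $z$ can be rewritten to $\triangleright$. This proves the following result.

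\begin{proposition}\label{prop:sound}
If a clean word equals the label of an accepting run in $W$, then its content lies in $\Lambda$.
\end{proposition}

\section{A thick complex in a random group}\label{sec:complex}

Let $G$ be the random group \eqref{eq:random}. Put $q=2k-1$, take logarithms to base $q$, and let
\[
b=\lfloor(\log\ell)/1000\rfloor,\qquad \mu=\lfloor b/4\rfloor,\qquad u=\lfloor\ell^{10^{-9}}\rfloor,\qquad d=u^2.
\]
Let $Q_0$ and $Q_1$ be copies of $\Z_d$. For large $\ell$, one can choose $m\equiv10\pmod\kappa$ and $b_1,\ldots,b_{m-1}\in\{b,b+1\}$ with sum $\ell-39b-2$, the first three and last three being equal to $b$.

The complex will be built from conjugates of $r_1$, each cut into $m$ edges. The $i$-th edge is said to be in \emph{slot} $i$, and its colour will lie in $Q_{i\bmod2}$. Subwords of $r_1$ are only approximately equidistributed, so a few dummy words are added to make the gluing exact. These will be the missing cells of the thick complex.

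\subsection{Lines}

For each colour $c$, choose a reduced word $g_c$ of length $13b$ that begins and ends with $a_1$ and has $a_1^{11b}$ in its centre. Choose two more such words $g_*$ and $g_{**}$. Arrange that all these words have distinct prefixes of length $\mu$ and distinct suffixes of length $\mu$.

For $c\in Q_1$ and $c'\in Q_0$, a cyclic conjugate of $r_1$ is \emph{$(c,c')$-suitable} if it has the form
\[
g_c\,e\,w_1w_2\cdots w_{m-1}\,e'\,g_c\,g_{c'},\qquad |w_i|=b_i,\quad w_1w_2w_3=w_{m-3}w_{m-2}w_{m-1}.
\]
Here $e=a_2$, unless $w_1$ begins with $a_2^{-1}$, in which case $e=a_2^{-1}$. The letter $e'$ depends in the same way on the last letter of $w_{m-1}$. A \emph{window} is a set of at most five consecutive indices $i$.

\begin{lemma}\label{lem:generic}
Almost surely:
\begin{enumerate}
\item no word of length at least $3\log\ell$ occurs twice in the cyclic words $r_j^{\pm1}$;
\item the words $a_1^{\pm11b}$ occur at most $\ell q^{-10b}$ times in them;
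\item for every pair $(c,c')$ and every window, each reduced word of the appropriate length occupies that window in $1\pm\ell^{-1/4}$ times its equal share of the $(c,c')$-suitable conjugates.
\end{enumerate}
\end{lemma}

\begin{proof}
A random reduced word is cyclically reduced with probability bounded away from $0$, so it suffices to consider random reduced words. Parts (1) and (2) follow from the expected numbers of occurrences.

For (3), count the starting points that give a suitable conjugate with a prescribed word in the window. Suitability says that a word $we'g_cg_{c'}g_cew$ with $|w|=3b$ occurs at a given point. Conditionally on this, $w$ is uniformly distributed. The letters form a stationary reversible Markov chain, so any window on either side is uniformly distributed too. Hence, apart from $O(\log\ell)$ starting points affected by the ends of $r_1$, the expected count does not depend on the prescribed word. It exceeds $\ell^{0.9}$. The chain mixes exponentially, so revealing one letter alters the conditional expectation by $O(\log\ell)$. By Azuma's inequality, almost surely all these counts are within $\ell^{0.6}$ of their expectations.
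\end{proof}

Fix relators with these properties, and fix $(c,c')$. Put $\eta=1/(4u^2)$ and $n_0=2kq^{7b}$. The \emph{quota} of a word in a window is $n_0$ divided by the number of reduced words of that length. It is an integer, and is at least $q^{2b-5}$.

Sample $\lfloor(1-\eta)n_0\rfloor$ suitable conjugates independently. By Chernoff's inequality, some sample fills a proportion between $1-2\eta$ and $1-\eta/2$ of every quota. Call the resulting sequences $(w_1,\ldots,w_{m-1})$ \emph{true lines}. The deficits in consecutive windows of size five agree on their overlap. So they can be chained together into further sequences, the \emph{false lines}, that fill every quota exactly.

To keep the false lines apart, give each line \emph{marks} $\sigma_1,\ldots,\sigma_{m-1}\in\Z_u$ as follows. Let $I_i$ be the window of indices within $2$ of $i$. Replace each line by $2u$ copies. For odd $i$, classify the lines by their words in $I_i$. Distribute the values of $\sigma_i$ equally within each class, giving $0$ to all false lines and all first copies. This is possible since $2\eta+1/(2u)\leq1/u$. One may take $\sigma_{m-1}=\sigma_1$, since corresponding classes for $I_1$ and $I_{m-1}$ contain the same true lines and equally many false ones.

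Now replace each line by $u$ copies. For even $i$, classify the lines by their words in $I_i$ and by $\sigma_{i-1}$ and $\sigma_{i+1}$. Because of the first copies, the proportion of false lines in a class is at most $2\eta\cdot2u=1/u$. So the values of $\sigma_i$ can be distributed equally within each class, with false lines receiving $0$.

For each $(c,c')$ there are now $n_1=2u^2n_0$ lines. False lines have all their marks $0$, and for $1\leq i\leq m-2$ the tuple
\begin{equation}\label{eq:tuple}
(w_{i-1},w_i,w_{i+1},w_{i+2},\sigma_i,\sigma_{i+1})
\end{equation}
is exactly equidistributed, subject to reducedness. [Here and below, omit anything indexed by $0$ or $m$.]

\subsection{Grids}

A \emph{right list} consists of $d$ reduced words of a given length and first letter, chosen uniformly subject to having distinct prefixes of length $\mu$. A \emph{left list} is defined dually. When a list is to adjoin a given word, its common letter is first chosen uniformly from those that cause no cancellation.

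For $1\leq i\leq m-2$, define a random \emph{$i$-grid}, whose rows are indexed by the colours of slot $i$ and whose columns are indexed by those of slot $i+1$.
\begin{itemize}
\item Choose a reduced word of length $2$ uniformly. Assign to the rows a left list of words $w_i$ ending with its first letter. Assign to the columns a right list of words $w_{i+1}$ beginning with its second.
\item Independently for each row, assign to its entries a left list of words $w_{i-1}$ adjoining $w_i$. Choose $\tau\in\Z_u$ uniformly, and give the entry in column $j$ the mark $\sigma_i=\tau+j$. Do the dual for each column.
\item Independently for each entry, choose uniformly a line for its pair of colours having the resulting tuple \eqref{eq:tuple}. Record the line if it is true; otherwise record only the word `false'.
\end{itemize}

The \emph{profile} of a row or column belonging to slot $i$ consists of its word $w_i$ and, for each of its entries, $w_{i-1}$, $w_{i+1}$, $\sigma_i$ and the record. Row $c$ of an $i$-grid and column $c$ of an $(i-1)$-grid have identically distributed profiles. In both cases $w_i$ and $\tau$ are uniform, and the two lists adjoining $w_i$ are independent. By the equidistribution of \eqref{eq:tuple}, the lines are then independent and uniform given $w_{i-1}$, $w_i$, $w_{i+1}$, $\sigma_i$.

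A grid is produced by at most $4d^2$ uniform choices, each from at most $n_1$ possibilities. So there is a multiset of $N=(n_1!)^{4d^2}$ grids that realizes the distribution exactly. Notice that $\log N\leq q^{8b}$.

Put $n=q^{9b}$. Erd\H{o}s \& Sachs \cite{ES} showed that there is a $2d$-regular graph of girth greater than $n$ with at most $8(2d)^n$ vertices. Let $\Delta$ be its bipartite double, with its edges properly coloured by $Q$. For each $i$ and each vertex $\delta$ of $\Delta$, take a copy of the multiset of $i$-grids. These grids are the vertices of a graph $Y$, and their rows and columns are its half-edges.

Let $\delta c$ be the neighbour of $\delta$ along the edge coloured $c$. For each slot $i$ with $2\leq i\leq m-2$, each colour $c$ of that slot and each $\delta$, match the columns $c$ of the $(i-1)$-grids over $\delta$ with the rows $c$ of the $i$-grids over $\delta c$. Use independent uniformly random bijections that preserve profiles. The half-edges in slots $1$ and $m-1$ remain unmatched.

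Label each edge, directed from lower slots to higher, by its word $w_i$. Each entry of a grid extends to a unique two-coloured \emph{thread} through slots $1,\ldots,m-1$. A thread is either false throughout, or records one true line and reads its words.

The words leaving a vertex have distinct prefixes of length $\mu$. So when the label of a non-backtracking walk is freely reduced, the \emph{centre} of each edge (its word less $\mu$ letters at each end) survives.

\begin{lemma}\label{lem:stray}
The bijections can be chosen so that the following holds. If a non-backtracking walk has $n$ edges, and its reduced label from the first centre to the last occurs in a cyclic word $r_j^{\pm1}$, then it has $4000$ consecutive edges on one true thread.
\end{lemma}

\begin{proof}
Fix the starting vertex, the colours of the edges, the amount of cancellation at each vertex, and the location in the relators. There are at most $2s\ell mN(2d)^{3n}\mu^n$ choices, and each prescribes the centre of every edge. The walk projects to $n$ distinct edges of $\Delta$, and so uses $n$ independent bijections. Therefore, given the past, each grid it meets is a random grid conditioned on the profile of the edge by which it is entered.

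Consider consecutive edges $e_1,e_2,e_3$, and condition on the past up to the profile of $e_1$. This determines whether they lie on one true thread. If they do not, the probability that they have the prescribed centres is at most $4q^{-b/2}$. There are three cases.
\begin{itemize}
\item Two consecutive edges are in the same slot. Then their words are different members of one list. Given the first, the centre of the second has any specified value with probability at most $q^{-(b-2\mu)}$.
\item The slots are distinct, and $e_1$ and $e_3$ have different colours. Then the word of $e_3$ belongs to the list beyond $e_2$, which the conditioning affects only through a different member. The same bound holds.
\item The edges lie on a false thread. Then the word of $e_3$ is distributed as the next word of a false line with three given words. False lines fill between $\eta/2$ and $2\eta$ of each quota, so this distribution is at most four times the uniform one.
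\end{itemize}
Divide the walk into blocks of $4000$ edges. The expected number of walks violating the lemma is at most
\[
2s\ell mN(2d)^{3n}\mu^n\bigl(16000\,q^{-b/2}\bigr)^{\lfloor n/4000\rfloor}.
\]
This tends to $0$, since $\log N=o(n)$, $(2d)^3\mu\leq\ell^{10^{-8}}$ and $q^{b/8000}\geq\ell^{10^{-7}}$.
\end{proof}

\subsection{Closing the threads}

Let $\Omega$ be the set of threads. Each has colours $c\in Q_1$ and $c'\in Q_0$, and satisfies $\sigma_1=\sigma_{m-1}$. For $1\leq i\leq m-1$, let $H_i=\Z_d$ act on $\Omega$ by keeping the edge in slot $i$ and translating the other colour. Then $H_i$ commutes with $H_{i+1}$, and the orbits of $H_i\times H_{i+1}$ are the grids.

Let $P$ be the permutation group generated by $H_1$ and $H_{m-1}$, and put $\Omega'=\Omega\times P$. Let $H_1$ and $H_{m-1}$ act on both factors, and the other $H_i$ on the first only. Consecutive groups still commute, and $P$ acts freely.

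Both $H_1$ and $H_{m-1}$ fix $c$ and translate $c'$ and $\sigma_1$ by the same amount. So $P$ preserves each set $\Omega'_{c,\tau}$ on which $c$ and $\tau=\sigma_1-c'\in\Z_u$ are constant. These sets have equal sizes. By choosing in each orbit a base point with $c'=0$, identify them all with one $P$-set in a way that preserves $c'$. Let $h\in H_m=\Z_d$ carry $\Omega'_{c,\tau}$ to $\Omega'_{c+h,\tau+h}$ by this identification. Then $H_m$ commutes with $H_1$ and $H_{m-1}$.

Form a graph whose edges in slot $i$ are the $H_i$-orbits on $\Omega'$ and whose vertices are the $(H_i\times H_{i+1})$-orbits, with indices modulo $m$. Each vertex meets one edge of each colour, and each element of $\Omega'$ gives a closed alternation of length $m$. Attach a $2$-cell along each true one. Among the $d$ elements on an edge in slot $i$, exactly $u$ have $\sigma_i=0$, where $\sigma_m$ means $\sigma_1$. So at most $u$ of them are false. Any connected component $\mathcal X$ is therefore a thick complex.

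Label the edges in slots $1$, $m-1$ and $m$ by $g_cew_1$, $w_{m-1}e'g_c$ and $g_{c'}$, and the others as in $Y$. At one vertex between slots $m-1$ and $m$, add loops labelled $g_*$ and $g_{**}$. The words leaving any vertex still have distinct prefixes of length $\mu$. Each $2$-cell reads a conjugate of $r_1$, so the labels define a homomorphism $\pi_1(\mathcal X)*F_2\to G$.

Suppose a non-trivial element lies in its kernel, and represent it by a walk with as few edges as possible. This walk does not backtrack, so its reduced label is non-empty. By Lemma~\ref{lem:generic}(1) and Theorem~\ref{thm:green}, the label contains a subword $v$ of some cyclic word $r_j^{\pm1}$ with $|v|>9\ell/10$.

By Lemma~\ref{lem:generic}(2), some subword of $v$ of length at least $q^{10b}/2$ avoids $a_1^{\pm11b}$. It contains the centres of $n$ consecutive edges, none of which is an added loop or lies in slot $m-1$, $m$ or $1$. These edges project to a non-backtracking walk in $Y$. By Lemma~\ref{lem:stray}, $4000$ consecutive ones lie on the boundary of a $2$-cell.

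These edges contribute more than $3\log\ell$ letters to $v$. By Lemma~\ref{lem:generic}(1), all of $v$ agrees with the boundary label of that cell. The words leaving a vertex have distinct prefixes, so the walk must follow the boundary for the whole of $v$, apart from $O(b)$ letters at the ends. It thus contains more than $m/2$ consecutive edges of the boundary, and can be shortened by a homotopy. This contradiction proves the following result.

\begin{proposition}\label{prop:embed}
Almost surely, there is a thick complex $\mathcal X$, with the above values of $m$ and $u$ and with $u^2$ colours on each side, such that $\pi_1(\mathcal X)*F_2$ embeds in $G$.
\end{proposition}

\section{Almost no one-relator group is Malcev coherent}\label{sec:main}

It remains to turn automata into subsemigroups. The device used is that of Lohrey \& Steinberg \cite{LoS}. Let $\mathcal A$ be a finite directed graph with vertex set $V$, each of whose edges has a value in a group $G_0$. Let $S(\mathcal A)$ be the subsemigroup of $G_0*F(V)$ generated by the elements $pgp'^{-1}$, one for each edge from $p$ to $p'$ with value $g$.

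\begin{lemma}\label{lem:graph}
If $p\neq p'$, then $pgp'^{-1}\in S(\mathcal A)$ if and only if some directed path from $p$ to $p'$ has value $g$. The universal group of $S(\mathcal A)$ is generated by the edges, subject to equating any two directed paths (possibly empty) that have the same ends and the same value.
\end{lemma}

\begin{proof}
These relations clearly hold in the universal group. Given a word in the edges, repeatedly delete subwords that are closed paths of value $1$. Divide what remains into maximal paths. These represent elements $p_ig_ip_i'^{-1}\neq1$ with $p_i'\neq p_{i+1}$. No cancellation occurs in their product, so the product determines the sequence of triples $(p_i,g_i,p_i')$. Both assertions follow.
\end{proof}

\begin{theorem}\label{thm:main}
Fix $k\geq2$ and $s\geq1$, and let $G$ be presented by $k$ generators and $s$ random cyclically reduced relators of length $\ell$. With probability tending to $1$ as $\ell\to\infty$:
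\begin{enumerate}
\item $G$ is not Malcev coherent;
\item $G$ has a finitely generated submonoid with undecidable membership problem;
\item every recursively enumerable language is accepted by a $G$-automaton.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $\mathcal X$ as in Proposition~\ref{prop:embed} and put $G_0=\pi_1(\mathcal X)$. Every $S(\mathcal A)$ embeds in $G$. Collapsing a spanning tree gives each walk in $\mathcal X$ a value in $G_0$. Walks with the same ends are homotopic if and only if they have the same value.

Fix $\Lambda$. Since $m\leq\ell$ and $m\to\infty$, for large $\ell$ one has $|\mathcal T|^2(2u+1)\leq B^{40}(2u+1)\leq u^2$. So $Q$ has room for the colours of Section~\ref{sec:automaton}. Propositions~\ref{prop:complete} and~\ref{prop:sound} give:
\begin{itemize}
\item[($\dagger$)] A word lies in $\Lambda$ if and only if it is the content of a clean word that, from some vertex of $\mathcal X$, is homotopic to the label of an accepting run.
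\end{itemize}
For a regular language over $Q$ and vertices $\xi,\xi'$ of $\mathcal X$, the walks from $\xi$ to $\xi'$ with words in this language are recognized by a trim automaton whose states lie over vertices of $\mathcal X$. Using empty transitions, give it a single source and a single sink. Regard it as a graph with values in $G_0$.

(1) Let $\Lambda$ be the set of relators in Theorem~\ref{thm:wreath}. For each pair $\xi,\xi'$, take the automaton for labels of accepting runs and the automaton for clean words, and identify their sources and their sinks. Let $\mathcal A$ be the disjoint union of these graphs. Map the free group on the edges of $\mathcal A$ to $F(a,t)$: send the edges of the first automata to $1$, and each edge of the second to its contribution to the content.

Consider the images of the relations in Lemma~\ref{lem:graph}. If both paths lie in a first automaton, the image is trivial. If both lie in a second, they spell subwords of clean words that are equal in $W$. These subwords are identical by Theorem~\ref{thm:green}, so again the image is trivial. Otherwise both paths run from source to sink. By ($\dagger$), the images of these last relations are precisely the relations $\lambda=1$ for $\lambda\in\Lambda$.

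If $S(\mathcal A)$ had a finite Malcev presentation, finitely many of its relations would imply the rest. Then finitely many words of $\Lambda$ would present $\Z\wr\Z$, contradicting Theorem~\ref{thm:wreath}.

(2) Let $\Lambda$ consist of the words $0^j\#v$ with $v$ in the $j$-th recursively enumerable subset of $\{0,1\}^*$. Let $\mathcal A$ be the disjoint union, over all $\xi,\xi'$, of the automata for the words $z_1^{-1}vz_3^{-1}$. Here $v$ is the label of an accepting run, and $z_1$ and $z_3$ are as in a clean word.

Given $\lambda$, list the finitely many walks whose word is a possible $z_2$ with content $\lambda$. For each, form $pgp'^{-1}$, where $g$ is its value and $p,p'$ are the source and sink corresponding to its ends. By ($\dagger$) and Lemma~\ref{lem:graph}, $\lambda\in\Lambda$ if and only if one of these elements lies in $S(\mathcal A)\cup\{1\}$. As $\Lambda$ is not recursive, membership in this submonoid is undecidable.

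(3) Keep the same $\Lambda$. Let a $G$-automaton guess a vertex of $\mathcal X$, follow a clean word while reading its content, and then follow the label of an accepting run backwards to the guessed vertex. By ($\dagger$), it accepts $\Lambda$. Its finite control can supply any fixed prefix $0^j\#$ and encode any alphabet in binary, so every recursively enumerable language is obtained.
\end{proof}

\section{Appendix: Baumslag--Solitar groups and one-relation semigroups}\label{sec:appendix}

This appendix is independent of Sections~\ref{sec:automaton}--\ref{sec:main}, and reuses their letters. For positive integers $m$ and $n$, let $\BS(m,n)=\gpres{x,y}{yx^m=x^ny}$.

Both counterexamples use overlapping words in the manner of \cite{CRRa} and \cite[Section~6]{Cai13}. Over the letters $A,B,C,D,E,F,H$, put
\begin{align*}
a&=AB,& b&=CB,& c&=DE,& d&=FE,& e&=H,\\
f&=A,& g&=BC,& h&=BD,& i&=EF,& j&=EH.
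\end{align*}
Two factorizations of a word into these ten can part only at $a$ and $f$. Following the overhang until they meet again shows that the minimal relations are $ab^kcd^le=fg^khi^lj$ for $k,l\geq0$.

\begin{lemma}\label{lem:family}
Let $S$ be a group-embeddable semigroup generated by $a,c,e,f,g,h,i,j$ and finitely many copies of $b$ and $d$. Suppose it is defined by one relation of the form $ab^kcd^ke=fg^khi^kj$ for each $k\geq0$, where each $b$ and $d$ stands for some copy. Then $S$ has no finite Malcev presentation.
\end{lemma}

\begin{proof}
The substitution $b,g\mapsto t^{-1}$; $d,i\mapsto t$; $a,c,h,j\mapsto a$; $e,f\mapsto1$ turns these relations into those of Theorem~\ref{thm:wreath}. So no finite subset of them implies the rest in a group.
\end{proof}

\begin{example}
The semigroup $\sgpres{x,y,t}{yx^2=x^2y}$ embeds in a group by Adyan's Theorem \cite{Ady}, and so is cancellative. Replace $A,\ldots,F$ by distinct products of three factors from $\{y,xy\}$, replace $H$ by $t$, and multiply $b$ and $i$ by $x^2$. Two products of the resulting elements are equal if and only if they spell the same word in $A,\ldots,H$ and have equally many factors $x^2$ in each interval cut out by the letters $t$. This forces $k=l$. By Lemma~\ref{lem:family}, this one-relation cancellative semigroup is not Malcev coherent.
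\end{example}

\begin{theorem}\label{thm:bs}
The group $\BS(m,n)$ is Malcev coherent if and only if $m=1$, $n=1$ or $m=n$. Consequently, every Baumslag--Solitar semigroup is Malcev coherent.
\end{theorem}

\begin{proof}
The map $x\mapsto(x,1)$, $y\mapsto(y,0)$ embeds $\BS(m,m)$ in $(\Z_m*\Z)\times\Z$. The direct product of a virtually free group and an abelian group is Malcev coherent \cite[Theorem~2]{Cai09}. This deals with $m=n$. The last assertion follows, since the semigroups with $m\neq n$ are Malcev coherent by \cite{Cai13}.

Next, regard $\BS(1,n)$, where $n\geq2$, as a group of maps $z\mapsto n^kz+\beta$, and call $k$ the \emph{height}. Let $S$ be a finitely generated subsemigroup. If any two principal right ideals of $S$ meet, or any two principal left ideals do, then its universal group is the subgroup it generates \cite[Section~1.10]{CP}. This subgroup is finitely presented \cite{Kro}.

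Suppose that heights of both signs occur. For any $s,t\in S$ there are $s',t'\in S$ such that $ss'$ and $tt'$ have height $0$. These commute, so $sS$ meets $tS$.

Otherwise, after inverting, rescaling and discarding an identity generator, assume that all heights are non-negative and all $\beta$ are integers. If all heights are positive, conjugation by a large translation makes every $\beta$ positive. Then $S$ lies in the Baumslag--Solitar semigroup, and \cite{Cai13} applies. If not, $S$ contains a translation by some $\tau\neq0$. Given $s,t\in S$, two distinct words of the same length in $st$ and $ts$ have values of $\beta$ congruent modulo $\tau$. One of them is a non-negative power of the translation times the other. Cancelling their common suffix shows that $Ss$ meets $St$.

Since $\BS(m,n)\cong\BS(n,m)$, it remains to treat $m>n\geq2$. Write $m=\gamma P$ and $n=\gamma Q$ with $P$ and $Q$ coprime. Put $Y=yx$ and $Z=y^{-1}x$. Consider words in $Y$, $Z$ and powers of $x$ whose exponents are divisible by both $m$ and $n$. These are reduced in the sense of Britton's Lemma. So two of them are equal if and only if they have the same sequence of letters $Y$ and $Z$, and corresponding prefixes differ on the right by a power $x^\lambda$, with $\lambda=0$ at the end. Call $\lambda$ the \emph{carry}. A carry passes $Y$ if $n\mid\lambda$, and is then multiplied by $P/Q$. It passes $Z$ if $m\mid\lambda$, and is then multiplied by $Q/P$. Thus $\Gamma=Y^4Z^8Y^4$ passes precisely the multiples of $M=\gamma(PQ)^4$, and leaves them unchanged.

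Choose distinct words $v_A,\ldots,v_H$, each with three letters $Y$ and three letters $Z$. Replace $A$, $B$, $D$, $E$ by $v_A\Gamma$, $v_B\Gamma$, $v_D\Gamma$, $v_E\Gamma$, and put
\[
C_\epsilon=v_C\,Y x^{\epsilon M/Q}\,\Gamma,\qquad F_\epsilon=v_F\,x^{-\epsilon M/Q}Z\,\Gamma,\qquad H=v_H\,Z\Gamma Y.
\]
Use $C_0$ in $g$ and $F_0$ in $i$. For $1\leq\epsilon\leq Q$, take copies $b_\epsilon=C_\epsilon B$ and $d_\epsilon=F_\epsilon E$. The sequences of letters $Y$ and $Z$ belonging to $A,\ldots,H$ form a prefix code, so equal products spell the same word in $A,\ldots,H$. When the carry is $0$, different copies of $b$, or of $d$, cannot stand opposite each other, as the resulting carry would not pass $\Gamma$.

Now compare $ab^kcd^le$ with $fg^khi^lj$, starting from carry $0$. Each $b_\epsilon$ changes a carry $M\lambda$ to $M(P\lambda+\epsilon)/Q$, and exactly one $\epsilon$ makes this a multiple of $M$. This defines a sequence $0=\lambda_0,\lambda_1,\ldots$, and $P\nmid\lambda_k$ for $k\geq1$ because $1\leq\epsilon\leq Q<P$. [This is numeration in the rational base $P/Q$; compare \cite{AFS}.] Each $d_\epsilon$ changes $M\lambda$ to $M(Q\lambda-\epsilon)/P$. From $\lambda_k$ with $k\geq1$, exactly one $\epsilon$ is possible, and it leads back to $\lambda_{k-1}$; from $\lambda_0$, none is. Finally, $M\lambda$ passes $H$ only if $P\mid\lambda$.

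So a relation arises only when $k=l$, and there is exactly one for each $k$, after which the carry is again $0$. Lemma~\ref{lem:family} completes the proof.
\end{proof}

The automaton of Section~\ref{sec:automaton} needs more colours as $m$ grows. This leaves the following question.

\begin{problem}
Fix the number of colours, with at least three on each side. Is the Coxeter group $W$ Malcev coherent for all sufficiently large $m$?
\end{problem}

\end{document}
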